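\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
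\newcommand{\sT}{\mathsf T}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}

\begin{center}
{\bf INELASTICITY OF SOLITON COLLISIONS\\
FOR THE ZAKHAROV SYSTEM IN ONE SPATIAL DIMENSION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}\small
{\sc Abstract.}
We study collisions of Langmuir solitons for the Zakharov system on the line.
Consider a solution which converges exponentially to a sum of two solitons in the energy space as $t\to+\I$.
We prove that it does not converge to any sum of solitons with distinct speeds as $t\to-\I$, provided that the amplitudes and the speeds lie outside the zero set of a nontrivial analytic function.
We assume neither smallness nor closeness to an integrable model.
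The result extends to any number of solitons if the slowest decaying interaction acts on an outermost soliton.
The obstruction is a sound wave produced by one soliton in the tail of its neighbor.
To detect it without describing the collision, we show that a solution which does not radiate decays exponentially in an exterior region.
\end{quote}

\section{Introduction}
This paper concerns the Zakharov system \cite{Za} on the line,
\[
 i\p_tu+\p_x^2u=nu,\qquad \p_t^2n-\p_x^2n=\p_x^2|u|^2,\qquad t\in\R,\ x\in\R,
\]
for the complex envelope $u$ of a Langmuir wave and the real ion density $n$.
Splitting $n=n_++n_-$ into right and left moving sound waves, we obtain
\begin{equation}\label{Z}
 i\p_tu+\p_x^2u=(n_++n_-)u,\qquad (\p_t\pm\p_x)n_\pm=\mp\tfrac12\p_x|u|^2 .
\end{equation}
We write $Z=(u,n_+,n_-)$ and $\cH=H^1(\R;\C)\times L^2(\R;\R)\times L^2(\R;\R)$.
The system is locally well-posed in $\cH$ (see \cite{GTV}) and conserves
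\begin{gather*}
 M=\int|u|^2,\qquad P=\int\big(\im(\bar u\p_xu)+n_+^2-n_-^2\big),\\
 E=\int\big(|\p_xu|^2+n_+^2+n_-^2+n|u|^2\big).
\end{gather*}
Hence all solutions are global and bounded in $\cH$.
For $p=(\la,c)\in(0,\I)\times(-1,1)$, put $\Omega_p=\la^2+c^2/4$, $\vp_p=\la\sqrt{2(1-c^2)}\sech(\la x)$ and
\[
 Q_p=(U_p,W_{+,p},W_{-,p}),\quad U_p=e^{icx/2}\vp_p,\quad W_{\pm,p}=-(1\pm c)\la^2\sech^2(\la x).
\]
The \emph{solitons} with parameter $p$ are the solutions
\[
 S(t,x)=\big(e^{i(\Omega_pt+\vartheta_0)}U_p,\,W_{+,p},\,W_{-,p}\big)(x-ct-x_0),\qquad \vartheta_0,x_0\in\R .
\]
We call a solution a \emph{multi-soliton as $t\to\pm\I$} if $\|Z(t)-\sum_jS_j(t)\|_\cH\to0$ in that limit, for finitely many solitons $S_j$ with distinct speeds.
Let $S_1,\dots,S_K$ be solitons with parameters $p_j=(\la_j,c_j)$ and $c_1<\dots<c_K$.
Rialland \cite{Ri} constructed a solution such that
\begin{equation}\label{multi}
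 \Big\|Z(t)-\sum_{j=1}^KS_j(t)\Big\|_\cH\lec e^{-\delta_0t}\quad(t\ge0)\quad\text{for some }\delta_0>0.
\end{equation}
The question is whether such a solution is also a multi-soliton on the other side of the collision.
Our main result gives a negative answer. Put
\[
 \Pi=\{(p_1,p_2)\,|\,0<\la_2\le\la_1,\ -1<c_1<c_2<1\}.
\]

\begin{thm}\label{main}
There is a relatively closed set $\Sigma\subset\Pi$ of Lebesgue measure zero with the following property.
Let $K\ge2$, let $Z$ be a solution of \eqref{Z} satisfying \eqref{multi}, and assume that
\begin{equation}\label{order}
 \ga:=\la_2(c_2-c_1)\le\la_i|c_i-c_j|\quad\text{for all }i\ne j
\end{equation}
and $(p_1,p_2)\notin\Sigma$. Then:

\noindent(i) $Z$ is not a multi-soliton as $t\to-\I$.

\noindent(ii) For every $\si<1$ and $a>0$, we have
$\displaystyle\limsup_{t\to-\I}|t|^a\|Z(t)\|_{\cH(x<\si t)}=\I$.
\end{thm}

\begin{rem}
For $K=2$, \eqref{order} means $\la_2\le\la_1$, which can be arranged by the reflection $x\mapsto-x$.
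Thus almost every two-soliton collision is inelastic, whatever the phases and positions are.
In (i), the number and the parameters of the solitons at $-\I$ are arbitrary, and no rate of convergence is assumed.
The symmetry
\begin{equation}\label{PT}
 (u,n_+,n_-)(t,x)\mapsto(\bar u,n_+,n_-)(-t,-x)
\end{equation}
gives the same statement for incoming solitons.
\end{rem}

\begin{rem}
$\Sigma$ is the zero set of the scattering amplitude in Definition \ref{defA}.
For almost every $p_1$, the exceptional values of $p_2$ are isolated.
We do not know whether $\Sigma$ is empty.
We also do not prove that the norm in (ii) stays away from zero.
\end{rem}

Let us recall the known results.
In dimension $d\ge4$, small solutions scatter at the critical regularity; see Bejenaru, Guo, Herr and Nakanishi \cite{BGHN}, Kato and Tsugawa \cite{KT}, and Candy, Herr and Nakanishi \cite{CHN}.
Candy and Nakanishi \cite{CN} recently proved scattering below the ground state for $d=4$.
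For $d=1$ there are solitons of arbitrarily small norm, so the long time behavior depends on how solitons interact with each other and with radiation.
Their orbital stability is due to Ohta \cite{Oh} and Wu \cite{Wu}.
Martel and Rialland \cite{MR} proved that small solitons have no internal mode.
Two limits of \eqref{Z} are integrable and have elastic collisions: the cubic Schr\"odinger equation, and the Yajima--Oikawa system \cite{YO}, in which sound moves in one direction only.
For \eqref{Z} itself, inelastic collisions were observed numerically in the 1970s \cite{DMR}, but we know of no proof.
Martel and Merle proved inelasticity for the quartic KdV equation \cite{MM2,MM3} and for the energy critical wave equation in five dimensions \cite{MM4}.
For Schr\"odinger equations, Perelman \cite{Pe} described the collision of a large and a small soliton on a long finite time interval.

We follow the general plan of \cite{MM3,MM4}: one computes a tail of the multi-soliton at large times, and shows that a solution without radiation cannot have it.
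Here the tail of $S_2$ has size $e^{-\ga t}$ at the position of $S_1$.
It produces a sound wave on the left of $S_1$, with spatial decay rate $\ga/(1-c_1)$.
Its amplitude solves a scattering problem at a complex frequency, and we compute it in a limit of Yajima--Oikawa type.

The main difficulty is to carry this exponentially small information through the collision.
The Schr\"odinger equation has neither finite speed of propagation nor the one-sided monotonicity of the KdV equation, and Schr\"odinger waves of large speed could absorb the sound wave.
We exclude this in two steps.
A momentum identity with weights of high degree, centered at a point in the future, turns a power decay in time into an exponential decay in space with a small rate.
A Paley--Wiener argument then doubles the rate repeatedly, until it exceeds $\ga/(1-c_1)$.

A second difficulty is that (i) assumes no rate at $-\I$.
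We show that the convergence of the phases and positions forces a power rate for the mass far from the solitons.
This needs a local decay estimate near a soliton of arbitrary size.
We obtain it from the virial method of \cite{KMM,Ma} and a resolvent estimate, in the spirit of \cite{CM}.

Section 2 contains the notation and the basic identities.
In Section 3 we study the linearized system and define $\Sigma$.
Section 4 deals with rates of convergence to multi-solitons, and Section 5 with the exterior region.
Theorem \ref{main} is proved in Section 6.

\section{notations and preliminary lemmas}
The letter $\eta$ denotes small positive constants which may change from line to line.
$\LR{\cdot,\cdot}$ is the real $L^2$ pairing of triples.
We write $\e=(v,m_+,m_-)$, $m=m_++m_-$, and
\[
 \cP(\e)=\im(\bar v\p_xv)+m_+^2-m_-^2,\qquad \cJ\e=(iv,0,0).
\]
We write \eqref{Z} as $\p_tZ=F(Z)=F_1Z+F_2(Z)$, where $F_1$ is linear and $F_2$ is quadratic.
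For $S=(U,W_+,W_-)$ and $W=W_++W_-$, we have $F_2(S+\e)=F_2(S)+\cK_S\e+F_2(\e)$, where
\[
 \cK_S\e=\big(-iWv-imU,\ -\p_x\re(\bar Uv),\ \p_x\re(\bar Uv)\big).
\]

\begin{lem}\label{ident}
Let $\e\in C_t\cH$ solve $\p_t\e=F(\e)+G$ with $G=(G_0,G_+,G_-)\in C_tL^2_x$.
Let $\Theta,\Phi$ be real weights which are bounded together with the derivatives appearing below. Then
\begin{align*}
 \frac d{dt}\int\Theta|v|^2&=\int\big(\Theta_t|v|^2+2\Theta_x\im(\bar vv_x)\big)+2\re\int\Theta\bar vG_0,\\
 \frac d{dt}\int\Phi\cP(\e)&=\int\Big(\Phi_t\cP(\e)+\Phi_x\big(2|v_x|^2+m_+^2+m_-^2+m|v|^2\big)-\tfrac12\Phi_{xxx}|v|^2\Big)\\
 &\quad+\im\int\bar G_0(2\Phi v_x+\Phi_xv)+2\int\Phi(m_+G_+-m_-G_-).
\end{align*}
\end{lem}
\begin{proof}
Each component solves a linear equation with constant coefficients and a source in $C_tL^2_x$.
So we may mollify in $x$, integrate by parts and pass to the limit.
The cubic terms in the second identity add up to $-\int\Phi\,\p_x(m|v|^2)$.
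\end{proof}

We denote the terms containing $G$ by $\Gamma$, and put
\[
 \mathcal Q_V=2|v_x-iVv/2|^2+(1-V)m_+^2+(1+V)m_-^2+m|v|^2 .
\]
If $a(t,x)$ and $V(t,x)$ satisfy $a_{xt}=-Va_{xx}$, then Lemma \ref{ident} gives
\begin{equation}\label{vir}
 \frac d{dt}\int\Big(a_x\cP(\e)+\frac{a_t}2|v|^2\Big)
 =\int\Big(a_{xx}\mathcal Q_V+\frac{a_{tt}-V^2a_{xx}-a_{xxxx}}2|v|^2\Big)+\Gamma .
\end{equation}
If $f=e^{-i\psi}v$ with $\psi_x=V/2$ and $\zeta$ is real, then
\begin{equation}\label{hardy}
 \int\Big(2\zeta^2|v_x-iVv/2|^2-\tfrac12(\zeta^2)_{xx}|v|^2\Big)=2\|(\zeta f)_x\|_{L^2}^2+\int(\zeta\zeta_{xx}-\zeta_x^2)|v|^2 .
\end{equation}

Next we fix $p$ and drop it from the notation.
We have $F(Q)=\Omega\cJ Q-c\p_xQ$, and the linearized operator in the frame of the soliton is
$\cL=F_1+\cK_Q-\Omega\cJ+c\p_x$.
In the real coordinates $(f_1,f_2,m_+,m_-)$ defined by $v=e^{icx/2}f$, $f=f_1+if_2$, it reads
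\begin{equation}\label{Lcoord}
\begin{gathered}
 \cL\e=\big(L_pf_2,\ -L_pf_1-\vp m,\ (c-1)m_+'-(\vp f_1)',\ (c+1)m_-'+(\vp f_1)'\big),\\
 L_p=-\p_x^2+\la^2-2\la^2\sech^2(\la x).
\end{gathered}
\end{equation}
We complexify in these coordinates, and extend $\LR{\cdot,\cdot}$ bilinearly. Put
\begin{gather*}
 \cN_0=\spn\{\cJ Q,\p_xQ\},\qquad \cN=\cN_0+\spn\{\p_\la Q,\p_cQ\},\\
 \ell_1=M'(Q),\quad\ell_2=P'(Q),\quad\ell_3=\cJ Q,\quad\ell_4=\p_xQ .
\end{gather*}
Let $H_p(\e)$ be the quadratic part of $(E+\Omega M-cP)(Q+\e)$.
We use the following facts from \cite{We}.
The operator $L_p$ is nonnegative with kernel $\R\vp$.
The operator $L_p^+=L_p-4\la^2\sech^2(\la x)$ has kernel $\R\vp'$, is nonnegative on $\vp^\perp$, and is coercive in $H^1$ on $\{\vp,\vp'\}^\perp$.

\begin{lem}\label{basic}
(i) $\cL$ vanishes on $\cN_0$ and maps $\spn\{\p_\la Q,\p_cQ\}$ onto $\cN_0$.
The functionals $\ell_1,\ell_2$ vanish on $\cN_0$ and on the range of $\cL$.

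\noindent(ii) The map $p\mapsto(M,P)(Q_p)$ is a local diffeomorphism.
Hence $\ell_1,\dots,\ell_4$ form a basis of the dual of $\cN$.

\noindent(iii) For some $C>0$, we have $\dist_\cH(\e,\cN_0)^2\lec H_p(\e)+C\LR{\e,\ell_1}^2$.
\end{lem}
\begin{proof}
For (i), differentiate the equation for $Q$ with respect to the phase, the position and $p$.
Also differentiate at $Z=Q$ the identity $\LR{M'(Z),F(Z)-\Omega\cJ Z+c\p_xZ}=0$ and its analogue for $P$.

For (ii), we have $M=4\la(1-c^2)$ and $P=cM/2+16c\la^3/3$.
The Jacobian is $4(1-c^2)(M/2+16\la^3/3)+128c^2\la^3>0$.

Finally, (iii) follows from
\[
 H_p(\e)=\int\big(f_1L_p^+f_1+f_2L_pf_2\big)+\sum_\pm(1\mp c)\Big\|m_\pm+\frac{\vp f_1}{1\mp c}\Big\|_{L^2}^2 .\qedhere
\]
\end{proof}

\section{the linearized system at a fixed frequency}
In this section we rescale $\la x$ to $x$, and write
\[
 s=\sech x,\quad \sT=\tanh x,\quad D=-i\p_x,\quad H=D^2+1,\quad L=H-2s^2 .
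\]
For $\nu\in\C\setminus\{0\}$, put
\[
 \te_\pm=\frac{1\pm c}2,\qquad k_\pm=\frac{\la\nu}{\pm1-c}.
\]
By \eqref{Lcoord}, the equation $\cL\e=-i\la^2\nu\e$ is equivalent to
\begin{equation}\label{E}
 Lh=\nu f,\qquad Lf-4s\sum_\pm\te_\pm q_\pm=\nu h,\qquad(D-k_\pm)q_\pm=D(sf).
\end{equation}
Here $(f,h)=(f_1,if_2)$ and $q_\pm=-(1\mp c)m_\pm/(\la\sqrt{2(1-c^2)})$.

We start with $\im\nu>0$. Define
\[
 \cB=\sum_\pm\te_\pm\,sD(D-k_\pm)^{-1}s,\qquad \cM(f,h)=(Lf-4\cB f-\nu h,\ Lh-\nu f).
\]

\begin{lem}\label{inv}
Let $\im\nu>0$, $\te_\pm\ge0$, $\te_++\te_-=1$ and $k_\pm/\nu\in\R\setminus\{0\}$.
Then $\cM:H^2\times H^2\to L^2\times L^2$ is invertible.
\end{lem}
\begin{proof}
$\cM$ is a compact perturbation of an invertible Fourier multiplier, so it suffices to prove injectivity.
Let $\cM(f,h)=0$. Pair the two equations with $\bar f$ and $\bar h$, add them, multiply by $\bar\nu$ and take the imaginary part.
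For $\xi\in\R$ and $k/\nu\in\R$, we have
\[
 \im\frac{\bar\nu\xi}{\xi-k}=-\im\nu\,\Big(1-\frac{|k|^2}{|\xi-k|^2}\Big).
\]
Hence
\[
 \int\big(\bar f(L-4s^2)f+\bar hLh\big)+4\sum_\pm\te_\pm|k_\pm|^2\|(D-k_\pm)^{-1}(sf)\|_{L^2}^2=0 .
\]
Since $f=Lh/\nu$ is orthogonal to $s$, all terms are nonnegative. Thus $f=0$, and then $h=0$.
\end{proof}

Assume now that $0<\im k_+<1$. We describe the response of the soliton to the sound wave $e^{ik_+x}$. Let
\begin{gather*}
 (f,h)=\cM^{-1}(4se^{ik_+x},0),\\
 r_+=\frac{e^{ik_+x}}{\te_+k_+}+(D-k_+)^{-1}(sf),\qquad r_-=(D-k_-)^{-1}(sf).
\end{gather*}
Then $f$, $h$ and $q_\pm=Dr_\pm$ solve \eqref{E}. We have
\[
 (H\mp\nu)(f\pm h)=2s^2(f\pm h)+4\cB f+4se^{ik_+x}.
\]
Therefore $f$, $h$, $(D-k_\pm)^{-1}(sf)$ and their first derivatives are $O(e^{-\eta|x|})$, locally uniformly in the parameters.
For $\mu=-i\la^2\nu$, we put
\[
 \Psi_\mu(y)=\Big(ih,\ f,\ \frac{\sqrt{2(1-c^2)}}{i(1-c)}\,r_+,\ \frac{\sqrt{2(1-c^2)}}{i(-1-c)}\,r_-\Big)(\la y).
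\]
The transpose of \eqref{Lcoord} and \eqref{E} give
\begin{equation}\label{adj}
 \LR{\cL\e,\Psi_\mu}=-\mu\LR{\e,\Psi_\mu}\qquad(\e\in C_c^\I).
\end{equation}
Moreover,
\begin{equation}\label{Psib}
 |\Psi_\mu|+|\Psi_\mu'|\lec
 \begin{cases}e^{|y|\re\mu/(1-c)}&(y<0),\\ e^{-\eta y}&(y>0),\end{cases}
\end{equation}
and the last two components $\Psi_\pm$ of $\Psi_\mu$ satisfy
\begin{equation}\label{Psipm}
 \vp\,\p_y(\Psi_+-\Psi_-)=4\la^2\big(\cB f+se^{ik_+x}\big),\qquad x=\la y .
\end{equation}

\begin{defn}\label{defA}
For $(p_1,p_2)\in\Pi$, let $p=p_1$ and
\[
 \ka=\frac{c_2-c_1}{2\la_1}+i\frac{\la_2}{\la_1},\qquad \nu=1+\ka^2,\qquad e_\ka=e^{-i\ka x}.
\]
Then $\re\nu>0$ and $0<\im k_+<\im\ka\le1$. We define
\[
 \cA(p_1,p_2)=\int_\R e_\ka\big(s^2(f+h)+2\cB f+2se^{ik_+x}\big)dx,\qquad \Sigma=\{\cA=0\}.
\]
\end{defn}

\begin{prop}\label{generic}
$\cA$ is real analytic in $p_1$ and holomorphic in $\ka$ near $\Pi$, and it does not vanish identically.
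Hence $\Sigma$ is relatively closed and has measure zero.
For almost every $p_1$, the set $\{p_2\,|\,(p_1,p_2)\in\Sigma\}$ is discrete.
\end{prop}
\begin{proof}
Analyticity follows from Lemma \ref{inv} and the decay estimates above.
Since $\Pi$ and its slices are convex, it remains to find a point where $\cA\ne0$.

Fix $\ka$ with $\re\ka>0$ and $0<\im\ka<1$.
The transposes $\cB^t$ and $\cM^t$ are obtained by replacing $k_\pm$ with $-k_\pm$.
There is a unique solution of $\cM^t(f^*,h^*)=0$ with $f^*-e_\ka,\ h^*-e_\ka\in H^2$, namely
\[
 (f^*-e_\ka,\,h^*-e_\ka)=(\cM^t)^{-1}\big(2s^2e_\ka+4\cB^te_\ka,\ 2s^2e_\ka\big).
\]
Pairing this with $\cM(f,h)=(4se^{ik_+x},0)$, and using $\nu f^*=Lh^*$ and $Ls=0$, we obtain
\begin{equation}\label{recip}
 \cA=2\int se^{ik_+x}f^*=\frac{2k_+}\nu\int h^*\,(k_+s-2is')\,e^{ik_+x}.
\end{equation}

We take $c_1=\la_1-1$ and let $\la_1\to0$.
Then $k_-=-\nu$ is fixed, while $k_+\to0$ and $\te_+\to0$.
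The norm of $D(D\mp k_+)^{-1}$ on $L^2$ is at most $1+|\nu|/\im\nu$.
So, by Lemma \ref{inv}, $h^*-e_\ka$ converges in $H^2$ to its value for $\te_+=0$, $\te_-=1$.
The limit problem can be solved explicitly. Put
\[
 k=-\nu,\qquad a=\ka(\ka-k)-1,\qquad b=2\ka-k .
\]
Then $\ka b-a=\nu$, $\ka a+b=\nu(\ka-k)$, and $\alpha:=a-ib=(\ka-i)^2(1+\ka+i)\ne0$.
Substitution shows that
\[
 \alpha h^*=(a-ib\sT)e_\ka,\qquad \alpha f^*=\alpha h^*+2s^2e_\ka,\qquad \alpha q^*=D^2(se_\ka)
\]
satisfy $Lh^*=\nu f^*$, $Lf^*-4sq^*=\nu h^*$ and $(D+k)q^*=D(sf^*)$.

Let $I=\int se_\ka=\pi/\cosh(\pi\ka/2)\ne0$.
Then $\int s'e_\ka=i\ka I$ and $\int\sT s'e_\ka=(\nu/2-1)I$. Thus
\[
 \alpha\int h^*s'=iI(\ka a+b-b\nu/2)=-i\nu kI/2 .
\]
By \eqref{recip}, $\cA/k_+\to2\nu I/\alpha\ne0$.
\end{proof}

Next we treat real frequencies. For small solitons, the absence of internal modes is proved in \cite{MR}.
For $k=0$, the factorization below is that of the cubic Schr\"odinger equation \cite{CGNT,Ma}.
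Complex continuation has been used before to exclude embedded eigenvalues for power nonlinearities; see the references in \cite{CGP}.

\begin{prop}\label{real}
Let $\mu\in\R$. Let $\e$ be complex valued with $f_1',f_2',m_\pm\in L^2(\R)$ and $(i\mu-\cL)\e\in\cN$.
Then $\e\in\cN$.
\end{prop}
\begin{proof}
Let $\mu=0$. By Lemma \ref{basic} (i) and (ii), $\cL\e\in\cN_0$.
So we may assume $\cL\e=0$ after subtracting an element of $\cN$.
Then $(1\mp c)m_\pm+\vp f_1$ is constant, hence zero.
It follows that $L_pf_2=L_p^+f_1=0$, and $\e\in\cN_0$.

For $\mu\ne0$, the operator $i\mu-\cL$ is bijective on $\cN$.
After complex conjugation if necessary, it suffices to prove the following: if $\nu>0$, then a solution of \eqref{E} with $f',h',q_\pm\in L^2$ vanishes.
Note that $k_+>0>k_-$.

\emph{Step 1. Reduction.}
Put $A_k=D-k+i\sT=s^{-1}(D-k)s$ for $k\in\R$, and $\mathsf P=H^2-\nu^2$.
Then $L=A_0A_0^*$ and $A_k^*A_k=(D-k)^2+1$.
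Since $e^{\mp x}He^{\pm x}=-\p_x^2\mp2\p_x$, we have
\[
 s^{-1}\,i[H^2,\sT]\,s^{-1}=\tfrac i2\big(e^{-x}H^2e^x-e^xH^2e^{-x}\big)=4D^3 .
\]
Therefore
\begin{equation}\label{inter}
 \mathsf PA_k=A_k\mathsf P+4sD^3s .
\end{equation}
Let $z=A_0^*h/\nu$, so that $f=A_0z$. Define $y_\pm$ by $k_\pm^2sy_\pm=q_\pm-(D+k_\pm)(sz)$.
Then $q_\pm=D^2(sy_\pm)$, and \eqref{E} gives
\begin{equation}\label{E2}
 A_{k_\pm}y_\pm=z,\qquad \mathsf Pz=4\sum_\pm\te_\pm sD^3(sy_\pm).
\end{equation}

The function $z$ and its derivatives grow at most polynomially, and $sy_\pm\in L^2$.
Integrating $(D-k_\pm)(sy_\pm)=sz$ from $+\I$ and from $-\I$, we see that $sy_\pm$, and hence $\mathsf Pz$, decay exponentially.
So near each end, $z$ is a polynomially bounded solution of $\mathsf Pz=0$ up to an exponentially small error.
The condition $(A_0z)'\in L^2$ excludes the oscillating and the linear solutions.
Consequently $z$ and $y_\pm$ converge exponentially at each end, and their derivatives decay exponentially.
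The limits are zero if $\nu\ne1$.

\emph{Step 2. The case $0<\nu\le1$.}
By \eqref{inter} and \eqref{E2}, $\sum_\pm\te_\pm A_{k_\pm}\mathsf Py_\pm=0$.
Pairing with $\bar z$, we get
\[
 \sum_\pm\te_\pm\int\overline{\big((D-k_\pm)^2+1\big)y_\pm}\ \mathsf Py_\pm=0,\qquad \mathsf P=D^2(D^2+2)+1-\nu^2 .
\]
By Plancherel's theorem, $y_\pm$ are constants.
Then $z=(i\sT-k_+)y_+=(i\sT-k_-)y_-$. Since $k_+\ne k_-$, this forces $z=0$.

\emph{Step 3. The case $\nu>1$.}
Put $\rho=\sqrt{1+\nu}>1$. We have
\[
 sD^3(sy_\pm)=s^2\big(A_0^2z+k_\pm A_0z+k_\pm^2z+k_\pm^3y_\pm\big).
\]
Thus \eqref{E2} is a first order system for $(z,z',z'',z''',y_+,y_-)$ whose coefficients are polynomials in $\sT$.
In the variable $w=e^{-2x}$, it has a regular singular point at $w=0$, and no other singular point in $|w|<1$.
The characteristic exponents at $x=+\I$ are $\pm\rho$, $\pm i\sqrt{\nu-1}$ and $1+ik_\pm$.
Only $-\rho$ has negative real part.
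Hence $e^{\rho x}z$ is a holomorphic function of $w$ in $|w|<1$.
In the same way, $e^{-\rho x}z$ is holomorphic in $|w|>1$, including $w=\I$.
Also $z$ is holomorphic in the strip $|\im x|<\pi/2$.
Therefore $g=(\cosh x)^\rho z$ is a single valued holomorphic function of $w$ on the Riemann sphere minus $\{-1\}$.

Near $x=i\pi/2$, put $t=x-i\pi/2$, so that $\sT=\coth t$.
The vector $Y=(z,tz',t^2z'',t^3z''',y_+,y_-)$ satisfies $tY'=(\mathsf A+O(t))Y$ with a constant matrix $\mathsf A$.
This matrix corresponds to the equations
\[
 z''''=4t^{-2}(\p_t-t^{-1})^2z,\qquad ty_\pm'=y_\pm .
\]
The indicial equation of the first one is $j(j-1)(j-2)(j-3)=4(j-1)(j-2)$, with roots $j=-1,1,2,4$.
Hence $|z|\lec|t|^{-1-\eta}$ in sectors, for every $\eta>0$.
Since $\rho>1$, we get $g\to0$ as $w\to-1$. By Liouville's theorem, $z=0$.

In both cases $f=0$, and \eqref{E} gives $q_\pm=0$ and $h=0$.
\end{proof}

\section{convergence to multi-solitons}
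Let $S=\sum_jS_j=(U,W_+,W_-)$ and $S_j=(U_j,W_{+,j},W_{-,j})$. The difference $\e=Z-S$ solves
\begin{equation}\label{eqe}
 \p_t\e=F(\e)+\cK_S\e+R,\qquad R=\sum_{i<j}\cK_{S_i}S_j .
\end{equation}
We first improve the rate in \eqref{multi}, using the localized energy of \cite{MM1}.

\begin{prop}\label{rate}
Assume \eqref{multi} and \eqref{order}. Then $\|\e(t)\|_\cH\lec e^{-\ga't}$ for $t\ge0$ and every $\ga'<\ga$.
\end{prop}
\begin{proof}
Norms are those of $\cH$, and $o(1)$ refers to $t\to\I$. By \eqref{order}, $\|R\|\lec e^{-\ga't}$.
Take smooth functions $\psi_j=\psi_j(x/t)$ with $\sum_j\psi_j^2=1$ and $\psi_j=1$ for $x/t$ near $c_j$. Put
\[
 \mathcal E=E(Z)-E(S)-\LR{E'(S),\e}+\sum_j\int\psi_j^2\big(\Omega_{p_j}|v|^2-c_j\cP(\e)\big).
\]
We have $F=JE'$ with the skew-symmetric operator $J=\frac12\operatorname{diag}(-i,-\p_x,\p_x)$.
Moreover $E(Z)$ is constant and $F(S)=\p_tS+R$. So the derivative of the first three terms of $\mathcal E$ is
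\begin{multline*}
 \LR{E'(Z)-E'(S)-E''(S)\e,\p_tS}+\LR{E'(Z)-E'(S),R}\\
 =\int\big(W_t|v|^2+2m\re(\bar U_tv)\big)+O(\|R\|\|\e\|).
\end{multline*}
By Lemma \ref{ident}, the derivative of the last sum in $\mathcal E$ is
\[
 \sum_j\int\Big(2\Omega_{p_j}m\im(\bar vU_j)+c_j\p_xW_j|v|^2+2c_jm\re(v\p_x\bar U_j)\Big)
\]
up to $O(t^{-1}\|\e\|^2+\|R\|\|\e\|)$.
The two main terms cancel, since $\p_tS_j=\Omega_{p_j}\cJ S_j-c_j\p_xS_j$.

Fix $0<\delta<\min(\delta_0,\ga')$, and put $\mathsf n(t)=\sup_{t'\ge t}e^{\delta(t'-t)}\|\e(t')\|<\I$.
Then $\mathsf n(t')\le e^{-\delta(t'-t)}\mathsf n(t)$ for $t'\ge t$. Integrating from $+\I$, we obtain
\[
 |\mathcal E(t)|\lec o(1)\mathsf n(t)^2+e^{-\ga't}\mathsf n(t).
\]
Let $\e_j$ be $\psi_j\e$ in the frame of $S_j$.
Then $\mathcal E=\sum_jH_{p_j}(\e_j)+o(1)\|\e\|^2$. With $\cL$ and $\ell_i$ taken at $p_j$, we also have
\[
 \frac d{dt}\LR{\e_j,\ell_i}=\LR{\cL\e_j,\ell_i}+O\big(o(1)\|\e\|+e^{-\ga't}\big).
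\]
For $i=1$, the first term on the right vanishes. So Lemma \ref{basic} (iii) gives
\[
 \dist_\cH(\e_j,\cN_0)\lec o(1)\mathsf n+(e^{-\ga't}\mathsf n)^{1/2}+e^{-\ga't}.
\]
For $i=3,4$, we have $|\LR{\cL\e_j,\ell_i}|\lec\dist_\cH(\e_j,\cN_0)$.
Hence $\LR{\e_j,\ell_i}$ satisfies the same bound, and so does $\|\e\|$.
Taking the supremum in the definition of $\mathsf n$, we conclude that $\mathsf n(t)\lec e^{-\ga't}$ for large $t$.
\end{proof}

In the rest of this section, no rate of convergence is assumed.
Fix $p_0=(\la_0,c_0)$, and let $\cL$, $\cN$, $\ell_i$ be taken at $p_0$.
With $\omega=\sech(\la_0x/4)$, we define in the coordinates $(f,m_+,m_-)$
\begin{gather*}
 \|\e\|_\loc=\|\omega\e\|_\cH,\qquad \|\e\|_w=\|\omega^2\e\|_{L^2\times H^{-1}\times H^{-1}},\\
 \|\e\|_B^2=\|\e\|_\loc^2+\int_{-B}^B\big(|f'|^2+|m_+|^2+|m_-|^2\big).
\end{gather*}

\begin{lem}\label{resolv}
For every $\eta>0$, there is $B\ge1$ such that
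\[
 \|\e\|_w\le\eta\|\e\|_B+B\Big(\|(i\mu-\cL)\e-\Xi\|_{H^{-1}(-B,B)}+\sum_{i=1}^4|\LR{\e,\ell_i}|\Big)
\]
for all $\mu\in\R$, all complex valued $\e$ and all $\Xi\in\cN$.
\end{lem}
\begin{proof}
Otherwise, there are counterexamples $(\mu_j,\e_j,\Xi_j)$ for $B=j$ with $\|\e_j\|_w=1$.
Then $\|\e_j\|_{j}\le1/\eta$.
By compactness, a subsequence converges in $\|\cdot\|_w$ to some $\e\ne0$.
The limit satisfies $f',m_\pm\in L^2(\R)$ and $\LR{\e,\ell_i}=0$ for all $i$.
Moreover $(i\mu_j-\cL)\e_j-\Xi_j\to0$ in $\mathcal D'$, and $\cN$ is closed in $\mathcal D'$.
If $\mu_j\to\mu\in\R$ along a subsequence, then $\e\in\cN$ by Proposition \ref{real}.
If $|\mu_j|\to\I$, we divide by $\mu_j$ and again get $\e\in\cN$.
This contradicts Lemma \ref{basic} (ii).
\end{proof}

\begin{prop}\label{norate}
Let $Z$ be a multi-soliton as $t\to+\I$, with speeds $c_j$. For $\epsilon>0$, let
$O(t)=\{x\,|\,\min_j|x-c_jt|>\epsilon t\}$. Then
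\[
 \int_T^{2T}\|u(t)\|_{L^2(O(t))}^2dt\lec T^{2/3}\qquad(T\ge1).
\]
\end{prop}
\begin{proof}
We may assume that $\epsilon$ is small. Fix one of the solitons, with parameter $p_0$.

\emph{Step 1. Modulation.}
By Lemma \ref{basic} (ii) and the implicit function theorem, for large $t$ we can write
\[
 Z=S^\sharp+\e,\qquad S^\sharp=\big(e^{i\vartheta(t)}U_{p(t)},W_{+,p(t)},W_{-,p(t)}\big)(y),\qquad y=x-X(t).
\]
Here $p,\vartheta,X$ are of class $C^1$, and $\e$ is orthogonal to $\ell_1(p),\dots,\ell_4(p)$ in the frame of $S^\sharp$.
Moreover $p\to p_0$, and $\vartheta-\Omega_{p_0}t$ and $X-c_0t$ converge.
The other solitons are included in $\e$.
So $\e$ is bounded in $\cH$, and tends to $0$ in $\cH(|y|<\epsilon t)$.
We evaluate the norms of $\e$ in the frame of $S^\sharp$, with $f=e^{-i\vartheta-ic(t)y/2}v$.

We have $\p_t\e=F(\e)+\cK_{S^\sharp}\e+\Xi$. In the moving frame,
\[
 \Xi=-\alpha\cJ Q_p+\beta\p_yQ_p-p'\cdot\p_pQ_p,\qquad \alpha=\vartheta'-\Omega_p,\quad\beta=X'-c .
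\]
Differentiating the orthogonality conditions gives $|\alpha|+|\beta|+|p'|\lec\|\e\|_\loc$.
By orthogonality, $(M,P)(Z)=(M,P)(Q_p)+(M,P)(\e)$.
Lemma \ref{ident} with constant weights shows that the derivative of $(M,P)(\e)$ is $O(\|\e\|_\loc^2)$. Hence
\begin{equation}\label{pprime}
 |p'|\lec\|\e\|_\loc^2 .
\end{equation}

\emph{Step 2. Virial estimate.}
We adapt the first virial estimate of \cite{KMM,Ma}.
Let $\chi\ge0$ be smooth with $\chi(y)=|y|$ for $|y|\ge1$. For large $A$, put
\[
 \zeta=e^{-\chi/A},\qquad \Phi(y)=\int_0^y\zeta^2,\qquad \mathcal D=\|(\zeta f)'\|_{L^2}^2+\sum_\pm\|\zeta m_\pm\|_{L^2}^2 .
\]
Below, the implicit constants are independent of $A$ and $B$, and $o(1)$ refers to $t\to\I$ with $A,B$ fixed.
By the Poincar\'e inequality,
\begin{equation}\label{poin}
 \|\e\|_B^2\lec\mathcal D+\|\e\|_w^2\qquad\text{if }A\ge A(B).
\end{equation}
Since $\e$ approaches the sum of the other solitons, $\int\Phi|v|^2$ has a limit $M_\I$. The functional
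\[
 \mathcal I=\int\Phi\big(\cP(\e)-\tfrac c2|v|^2\big)+\tfrac c2M_\I
\]
is bounded. By Lemma \ref{ident},
\begin{align*}
 \mathcal I'={}&\int\big(\zeta^2\mathcal Q_c-\tfrac12(\zeta^2)''|v|^2\big)-\beta\int\zeta^2\big(\im(\bar ff')+m_+^2-m_-^2\big)\\
 &-\frac{c'}2\Big(\int\Phi|v|^2-M_\I\Big)+\Gamma .
\end{align*}
The second and third terms are $o(1)(\mathcal D+\|\e\|_\loc^2)$, by $\|\zeta\e\|_{L^2}\to0$ and \eqref{pprime}.

In $\Gamma$, the two terms $\pm2\int\Phi m\re(\bar U^\sharp v_x)$ cancel, where $U^\sharp$ is the first component of $S^\sharp$.
Every other term coming from $\cK_{S^\sharp}\e$ contains an undifferentiated factor $v$.
Its coefficient is $O(\omega^3)$, because $|\Phi|\le|y|$.
The terms coming from $\Xi$ are $O(|\alpha|+|\beta|+|p'|)\|\e\|_w$.
Thus $|\Gamma|\lec\|\e\|_\loc\|\e\|_w$.

For the cubic term, integration by parts on each half line gives
\[
 \int\zeta^2|f|^4\sim\int e^{2|y|/A}|\zeta f|^4\lec A\int\zeta|f|^3|(\zeta f)'| .
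\]
Splitting at $|y|=\epsilon t$, we get $\int\zeta^2|f|^4\le o(1)\mathcal D+C_Ae^{-\epsilon t/A}$.
Finally, $\zeta\zeta''-\zeta'^2=-\zeta^2\chi''/A$ is supported in $[-1,1]$.
By \eqref{hardy} and \eqref{poin}, we conclude that for large $T_0$ and all $T>T_0$,
\begin{equation}\label{vir2}
 \int_{T_0}^T\|\e\|_B^2\,dt\le C_B+C_0\int_{T_0}^T\|\e\|_w^2\,dt,
\end{equation}
where $C_0$ does not depend on $B$.

\emph{Step 3. Local decay.}
In the coordinates $(f,m_+,m_-)$, we have
\[
 \|\p_t\e-\cL\e-\Xi_0(t)\|_{H^{-1}(-B,B)}+\sum_i|\LR{\e,\ell_i(p_0)}|=o(1)\|\e\|_\loc
\]
for some $\Xi_0(t)\in\cN$.
We multiply $\e$ by a cutoff in time, equal to $1$ on $[T_0+1,T-1]$ and supported in $[T_0,T]$.
We apply Lemma \ref{resolv} to its Fourier transform in $t$. Plancherel's theorem gives
\[
 \int_{T_0}^T\|\e\|_w^2\,dt\le C_B+\big(2\eta^2+o_{T_0\to\I}(1)\big)\int_{T_0}^T\|\e\|_B^2\,dt .
\]
We choose $\eta^2=1/(8C_0)$, and then $B$, $A$ and $T_0$ in this order.
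By \eqref{vir2}, $\|\e\|_\loc\in L^2(T_0,\I)$.

\emph{Step 4. The rate.}
Divide $[T,2T]$ into intervals $I$ of length $\sim T^{2/3}$.
The functions $\vartheta-\Omega_{p_0}t$ and $X-c_0t$ are bounded, and $\alpha,\beta\in L^2_t$.
So the averages of $\Omega_p-\Omega_{p_0}$ and $c-c_0$ over each $I$ are $O(T^{-1/3})$.
By \eqref{pprime}, the sum over $I$ of the oscillations of $p$ on $I$ is $O(1)$.
Since $(\Omega_p,c)$ are local coordinates for $p$, we get
\[
 \int_T^{2T}|p-p_0|\,dt\lec T^{2/3}.
\]
By orthogonality to $\ell_1(p)$, the mass of $u$ in $|x-c_0t|\le\epsilon t$ is at least $M(Q_p)-Ce^{-\eta t}$.
The total mass equals the sum of the masses of the limiting solitons.
Summing over the solitons, we obtain the proposition.
\end{proof}

\section{exponential decay in the exterior region}
In this section $Z$ satisfies \eqref{multi} and \eqref{order}.
We assume that it does not radiate to the left as $t\to-\I$, in the following sense.
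For some $\si\in(c_K,1)$ and $a\in(0,1)$,
\begin{equation}\label{H}
 \lim_{t\to-\I}\|Z(t)\|_{\cH(x<\si t)}=0,\qquad \int_{-2T}^{-T}\|u\|_{L^2(x<\si t)}^2dt\lec T^{1-a}\quad(T\ge1).
\end{equation}
Fix $\si_*\in(\si,1)$, and put
\[
 b_*=\frac\ga{\si_*-c_1},\qquad d=\frac{\si_*-\si}{40},\qquad \mathcal V=(\si+36d,\si_*),\qquad w_{b,V}=e^{b(Vt-x)} .
\]
By \eqref{order}, we have $\ga/(1-c_1)<b_*<\la_j$ for all $j$.

Let $\e=Z-\chi(t)S$, where $\chi$ is smooth, $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$.
Then $\p_t\e=F(\e)+G$, where $G=0$ for $t\le0$ and $G=\cK_S\e+R$ for $t\ge1$. We claim that
\begin{equation}\label{Gb}
 \|w_{b,V}G(t)\|_{L^2}\lec e^{-\eta t}\qquad(t\ge0,\ 0\le b<b_*,\ \si\le V\le\si_*).
\end{equation}
Indeed, $b(V-c_1)<\ga$ and $w_{b,V}(|S_j|+|\p_xS_j|)\lec e^{b(V-c_1)t}$.
So Proposition \ref{rate} controls $\cK_S\e$.
On $x\ge c_1t$, we use $\|R\|_{L^2}\lec e^{-\ga't}$.
On $x<c_1t$, each term of $R$ has a factor with $j\ge2$, which is $O(e^{-\ga t-\la_j|x-c_1t|})$.
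The terms for $0\le t\le1$ are controlled by $b<\la_j$.

\begin{prop}\label{exterior}
Assume \eqref{H}. Then $w_{b,V}(v,v_x,m_+,m_-)\in L^2(\R^2)$ for all $0<b<b_*$ and $V\in\mathcal V$.
\end{prop}

We divide the proof into three lemmas.

\begin{lem}\label{seed}
There is $b_0>0$ such that $w_{b,V}v\in L^2(\R^2)$ for $0<b<b_0$ and $V\in\mathcal V$.
\end{lem}
\begin{proof}
For $\si_0\in[\si,\si+18d]$, put
\[
 M_0(t)=\|v(t)\|^2_{L^2(x<\si_0t)},\qquad \Lambda(T)=\frac1T+\int_{-\I}^T\frac{M_0(t)^2}{2T-t}\,dt .
\]
By \eqref{H} and \eqref{multi}, $\Lambda(T)\lec T^{-a}$.
We claim that there is a small $c_0>0$ such that, for large $T$,
\begin{equation}\label{claim}
 \frac1T\int_{-T}^T\|v(t)\|_{L^2(x<\si_0t-9dT)}^2dt\lec2^{-N},\qquad N=\lfloor c_0/\Lambda(T)\rfloor .
\end{equation}

We use the variables $\tau=2T-t\in[T,\I)$ and $X=2\si_0T-x$, and replace $v$ by $\bar v$.
By \eqref{PT}, $\e$ solves the same system, with a source of the same modulus.
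Note that $X/\tau=\si_0+(\si_0t-x)/\tau$. Define
\[
 \zeta(\xi)=\big(2z(2-z)\big)_+^N,\quad z=\frac{\xi-\si_0}d,\qquad \alpha''=\zeta^2,\quad\alpha(\xi)=0\ \ (\xi\le\si_0).
\]
Where $\zeta>1$, the logarithmic derivative of $\zeta$ is $O(N)$ in a neighborhood of fixed size.
Considering separately $\zeta>1$ and $\zeta\le1$, we obtain
\begin{equation}\label{zeta}
 \zeta^2\lec N\alpha'+1,\qquad|\zeta\zeta''-\zeta'^2|\lec N(N\alpha'+1).
\end{equation}
Also $\alpha'+\alpha''\lec e^{8Nz}$ for $z\ge0$, $\alpha'\lec4^N$, and $\alpha'\gtrsim2^N$ for $z\ge2$.

Put $g(\tau)=N\tau^{-3}+M_0^2\tau^{-1}$, and define $Y(\tau)$ by
\[
 Y''=-C_1Ng-\frac{dT}{2\tau^2},\qquad Y'(\I)=0,\qquad Y(T)=0 .
\]
Here $C_1$ is a large constant.
Since $N\int_T^\I g\le N^2T^{-2}+N\Lambda\le2c_0$, we have $0\le Y'\le d$ if $c_0$ is small.
Thus $0\le Y\le d\tau$. We apply \eqref{vir} with
\[
 a(\tau,X)=\tau\alpha(\xi),\qquad\xi=\frac{X-Y(\tau)}\tau,\qquad V=\xi+Y' .
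\]
Then $a_X=\alpha'$, $a_{XX}=\zeta^2/\tau$, $a_{X\tau}=-Va_{XX}$ and $a_{\tau\tau}-V^2a_{XX}=-Y''\alpha'$.
Moreover $|a_\tau|\lec\alpha'$.
The weight is supported in $x\le\si_0t$, and $\si_0\le V\le\si_0+3d<\si_*$ on the support of $\zeta$.
So the terms $(1\mp V)m_\pm^2$ are coercive. With $f$ as in \eqref{hardy}, we have
\[
 \int\zeta^2|v|^4\le M_0\|\zeta v\|_{L^\I}^2\le2M_0\|\zeta v\|_{L^2}\|(\zeta f)_X\|_{L^2}.
\]
Hence the cubic term is absorbed, up to $C\tau^{-1}M_0^2\int\zeta^2|v|^2$.
Let $\mathcal I(\tau)$ be the functional in \eqref{vir}. By \eqref{hardy} and \eqref{zeta},
\[
 \mathcal I'\ge\Big(-\frac{Y''}2-CNg\Big)\int\alpha'|v|^2-Cg-|\Gamma|\ge\frac{dT}{4\tau^2}\int\alpha'|v|^2-Cg-|\Gamma|,
\]
if $C_1\ge2C$.

On the support of the weight, $8Nz\le8c_0(\si_0t-x)/d$, because $N\le c_0T$.
So $\alpha'+\alpha''\lec w_{b_*/2,\si_0}$ if $c_0$ is small.
By \eqref{Gb}, $\int|\Gamma|\,d\tau\lec1$.
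By Proposition \ref{rate}, $|\mathcal I(T)|\lec4^Ne^{-\ga T}\lec1$ if $c_0$ is small.
By \eqref{H}, $\mathcal I(\tau)\to0$ as $\tau\to\I$.
For $|t|\le T$ and $x<\si_0t-9dT$, we have $\tau\le3T$ and $z\ge2$.
Integration in $\tau$ now gives \eqref{claim}.

We apply \eqref{claim} twice. For $\si_0=\si$, we have $N\gtrsim T^a$.
Restricting to $t\in[-T,-T/2]$, we see that $\|v\|^2_{L^2(x<\si_1t)}$ is integrable in $t$, where $\si_1=\si+18d$.
So for $\si_0=\si_1$, we have $\Lambda(T)\lec1/T$ and $N\gtrsim T$. Thus
\[
 \int_{-T}^T\|v(t)\|_{L^2(x<\si_1t-9dT)}^2dt\lec e^{-\eta T}.
\]
Summing over dyadic $T$, we get $w_{b,V}v\in L^2$ on the region $\si_1t-x\ge18d|t|+C$, for small $b$.
On its complement, $w_{b,V}\lec e^{-b(V-\si-36d)|t|}$ for $t<0$, and $w_{b,V}\lec e^{Cbt}$ for $t>0$.
There we use the boundedness of $\e$ and Proposition \ref{rate}.
\end{proof}

\begin{lem}\label{upgrade}
Let $0<b<b_*$, $V\in\mathcal V$ and $w_{b,V}v\in L^2(\R^2)$. Then $w_{b,V}(v_x,m_+,m_-)\in L^2(\R^2)$.
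\end{lem}
\begin{proof}
We apply \eqref{vir} with $a_x=\Phi(x-Vt)$ and $a_t=-V\Phi(x-Vt)$, where
\[
 \Phi'(y)=e^{2br}\sech\big(2b(y+r)\big),\qquad\Phi(+\I)=0,\qquad r>0 .
\]
Uniformly in $r$, we have $|\Phi'''|\lec\Phi'$ and $\Phi'+\Phi^2/\Phi'\lec w_{b,V}^2$.
The functional tends to $0$ as $t\to+\I$, by \eqref{multi}.
It also tends to $0$ as $t\to-\I$, by \eqref{H} and $V>\si$.
Since $v$ is bounded, the Cauchy--Schwarz inequality gives
\[
 \iint\Phi'\big(|v_x|^2+m_+^2+m_-^2\big)\lec\iint w_{b,V}^2\big(|v|^2+|G|^2\big).
\]
We let $r\to\I$ and use \eqref{Gb} and Fatou's lemma.
\end{proof}

\begin{lem}\label{double}
Let $0<b_1<b_*$. Suppose that $w_{b,V}v\in L^2(\R^2)$ for all $0<b<b_1$ and $V\in\mathcal V$.
Then the same holds with $b_1$ replaced by $b_2=\min(2b_1,b_*)$.
\end{lem}
\begin{proof}
We have $i\p_tv+\p_x^2v=\mathsf F:=mv+iG_0$. By Lemma \ref{upgrade}, \eqref{Gb} and
\[
 \|w_{b,V}mv\|_{L^1_tL^2_x}\le\|w_{b/2,V}m\|_{L^2_{t,x}}\|w_{b/2,V}v\|_{L^2_tL^\I_x},
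\]
we get $w_{b,V}\mathsf F\in L^1_tL^2_x$ for $0<b<b_2$ and $V\in\mathcal V$.
The admissible exponents $(b,bV)$ form an open set.
So we may insert a factor $e^{\eta(|t|+|x|)}$ in this estimate and in the assumption.

Consider the Fourier transforms in $x$ at $\xi\in\C$, and write $b=-\im\xi$.
For a.e. $t$, $\hat v(t,\cdot)$ is holomorphic in $0<b<b_1$, and $\hat{\mathsf F}(t,\cdot)$ is holomorphic in $0<b<b_2$.
Note that $|e^{i\xi^2t}|=e^{2bt\re\xi}$. For $0<b<b_2$, define the holomorphic functions
\begin{align*}
 g_1(t,\xi)&=-i\int_{-\I}^te^{i\xi^2(t'-t)}\hat{\mathsf F}(t',\xi)\,dt'\qquad(2\re\xi>\inf\mathcal V),\\
 g_2(t,\xi)&=i\int_t^\I e^{i\xi^2(t'-t)}\hat{\mathsf F}(t',\xi)\,dt'\qquad(2\re\xi<\sup\mathcal V).
\end{align*}
Let $0<b<b_1$. By the assumption, $e^{i\xi^2t}\hat v(t,\xi)\to0$ along a sequence $t\to-\I$ in the domain of $g_1$, and along a sequence $t\to+\I$ in the domain of $g_2$.
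So both $g_1$ and $g_2$ equal $\hat v$ for $0<b<b_1$.
By the identity theorem, $g_1=g_2$ on the whole rectangle $2\re\xi\in\mathcal V$, $0<b<b_2$.
Hence $\hat v(t,\cdot)$ extends holomorphically to the strip $0<b<b_2$.

We use $g_1$ for $2\re\xi\ge V$ and $g_2$ for $2\re\xi<V$. Minkowski's inequality gives
\[
 \|\hat v(t,\cdot-ib)\|_{L^2}\lec e^{-bVt}\|w_{b,V}\mathsf F\|_{L^1_tL^2_x}.
\]
By the Paley--Wiener theorem, $w_{b,V}v\in L^\I_tL^2_x$. Varying $V$ slightly, we obtain $w_{b,V}v\in L^2(\R^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exterior}]
Starting from Lemma \ref{seed}, we apply Lemma \ref{double} finitely many times, and then Lemma \ref{upgrade}.
\end{proof}

\section{the proof of the main theorem}

\begin{prop}\label{vanish}
Assume \eqref{multi}, \eqref{order} and \eqref{H}. Then $\cA(p_1,p_2)=0$.
\end{prop}
\begin{proof}
We may assume that $S_1$ has phase and position $0$ at $t=0$.
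We work for $t\ge1$ in the frame of $S_1$, with $y=x-c_1t$ and $\la=\la_1$. By \eqref{eqe},
\[
 \p_t\e=\cL\e+\mathcal R,\qquad\mathcal R=F_2(\e)+\sum_{j\ge2}\cK_{S_j}\e+R .
\]
Let $\ka,\nu$ be as in Definition \ref{defA}, and put $\mu_0=-i\la^2\nu$.
Then $\re\mu_0=\ga$ and $\im\mu_0\ne0$.
We consider $\mu=\mu_0-\delta$ with $\delta\downarrow0$.
The bounds \eqref{Psib} are uniform in $\delta$.

Fix $b_1\in(\ga/(1-c_1),b_*)$. Proposition \ref{exterior} with $(b,V)$ close to $(b_*,\si_*)$ gives
\begin{equation}\label{left}
 \int_1^\I e^{2\ga't}\int_{-\I}^0e^{2b_1|y|}\big(|\e|^2+|v_y|^2\big)\,dy\,dt<\I\qquad\text{for every }\ga'<\ga .
\end{equation}
Fix $t_1\ge1$ at which the inner integral is finite.
By \eqref{left}, \eqref{Psib} and Proposition \ref{rate}, the function $e^{\mu t}\LR{\e,\Psi_\mu}$ is integrable on $(t_1,\I)$.
The same bounds justify \eqref{adj} for $\e$, after a cutoff in $y$. Hence
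\begin{equation}\label{lap}
 \int_{t_1}^\I e^{\mu t}\LR{\mathcal R,\Psi_\mu}\,dt=-e^{\mu t_1}\LR{\e(t_1),\Psi_\mu}=O(1)\qquad(\delta\downarrow0).
\end{equation}
We show that all terms on the left stay bounded, except for one.

The contribution of $F_2(\e)$ is bounded, by \eqref{left} for $y<0$ and by Proposition \ref{rate} for $y>0$.
For $j\ge2$, we have $\|\,|S_j|(|\Psi_\mu|+|\Psi_\mu'|)\|_{L^2}\lec e^{-\eta t}$, since $\la_j>b_*$.
So the contribution of $\cK_{S_j}\e$ is bounded, again by Proposition \ref{rate}.

Next we consider $R$. We discard terms whose pairing with $\Psi_\mu$ is $O(e^{-(\ga+\eta)t})$.

Let $i,j\ge2$. On $y\ge\eta t$, we use $\|R\|_{L^2}\lec e^{-\ga't}$ and the decay of $\Psi_\mu$.
On $y\le\eta t$, we use that both $S_i$ and $S_j$ are $O(e^{-(\ga-C\eta)t-b_*(\eta t-y)})$.
So $\cK_{S_i}S_j$ can be discarded.

Let $i=1$ and $j\ge3$. Put $\la'=\min(\la_1,\la_j)$.
Then $|S_j|\lec e^{\la'(y-(c_j-c_1)t)}$, and $\la'(c_j-c_1)>\ga$ by \eqref{order}.
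So $\cK_{S_1}S_j$ can also be discarded.

Finally, consider $\cK_{S_1}S_2$.
In the coordinates of $S_1$, the left tail of $U_2$ is the function $\mathsf u$ given by
\[
 \bar{\mathsf u}(t,y)=C_2\,e^{-i\ka\la y}e^{-\mu_0t},\qquad C_2\ne0 .
\]
Both $W_{\pm,2}$ and the error made by replacing $U_2$ with $\mathsf u$ are
$O\big(e^{(\la_2+\eta)(y-(c_2-c_1)t)}\big)$, for any small $\eta$.
Since $\la_2\le\la_1$, these terms can be discarded. What remains is
\[
 R_0=\big(-2\la^2s^2\im\mathsf u,\ 2\la^2s^2\re\mathsf u,\ -\p_y(\vp\re\mathsf u),\ \p_y(\vp\re\mathsf u)\big),\qquad s=\sech(\la y).
\]
We expand $R_0$ in terms of $\bar{\mathsf u}$ and $\mathsf u$. By \eqref{Psipm},
\[
 \LR{R_0,\Psi_\mu}=C_2\la\,\cA_\mu e^{-\mu_0t}+O(1)\,e^{-\bar\mu_0t},
\]
where the coefficient $O(1)$ does not depend on $t$.
Here $\cA_\mu$ is the integral in Definition \ref{defA}, with the same $\ka$ but with $f,h,\cB,k_+$ taken at the frequency $i\mu/\la^2$.
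In particular $\cA_\mu\to\cA(p_1,p_2)$ as $\delta\downarrow0$.
Since $\im\mu_0\ne0$, the second term has a bounded contribution to \eqref{lap}.
The first term contributes $C_2\la\cA_\mu e^{-\delta t_1}/\delta$.
This must be bounded as $\delta\downarrow0$, and so $\cA(p_1,p_2)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be as in Definition \ref{defA}. It is relatively closed and has measure zero by Proposition \ref{generic}.
By Proposition \ref{vanish}, it suffices to show that \eqref{H} holds if (i) or (ii) fails.

Suppose that (ii) fails for some $\si$ and $a$.
For $t<0$, the region $x<\si t$ shrinks as $\si$ increases.
So we may assume $\si>c_K$ and $a<1$, and \eqref{H} follows.

Suppose that (i) fails.
Choose $\si<1$ larger than $c_K$ and larger than all the speeds of the solitons at $-\I$.
Then the first condition in \eqref{H} holds.
The second one holds with $a=1/3$, by Proposition \ref{norate} applied to the image of $Z$ under \eqref{PT}.
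\end{proof}

\begin{thebibliography}{99}
\bibitem{BGHN} I. Bejenaru, Z. Guo, S. Herr and K. Nakanishi, \emph{Well-posedness and scattering for the Zakharov system in four dimensions}, Anal. PDE \textbf{8} (2015).
\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. \textbf{25} (2023).
\bibitem{CN} T. Candy and K. Nakanishi, \emph{Scattering for the 4D Zakharov system below the ground state}, arXiv:2606.19634.
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007/08).
\bibitem{CGP} C. Collot, P. Germain and E. Pacherie, \emph{Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states}, arXiv:2503.02957.
\bibitem{CM} S. Cuccagna and M. Maeda, \emph{The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, arXiv:2404.14287.
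\bibitem{DMR} L. M. Degtyarev, V. G. Makhankov and L. I. Rudakov, \emph{Dynamics of the formation and interaction of Langmuir solitons and strong turbulence}, Sov. Phys. JETP \textbf{40} (1975).
\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. \textbf{151} (1997).
\bibitem{KT} I. Kato and K. Tsugawa, \emph{Scattering and well-posedness for the Zakharov system at a critical space in four and more spatial dimensions}, arXiv:1512.00551.
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, arXiv:1903.12460.
\bibitem{Ma} Y. Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, arXiv:2110.01492.
\bibitem{MM1} Y. Martel and F. Merle, \emph{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006).
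\bibitem{MM2} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. \textbf{174} (2011).
\bibitem{MM3} Y. Martel and F. Merle, \emph{On the nonexistence of pure multi-solitons for the quartic gKdV equation}, Int. Math. Res. Not. (2015).
\bibitem{MM4} Y. Martel and F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. \textbf{214} (2018).
\bibitem{MR} Y. Martel and G. Rialland, \emph{Non-existence of internal mode for small solitary waves of the 1D Zakharov system}, arXiv:2511.01116.
\bibitem{Oh} M. Ohta, \emph{Stability of solitary waves for the Zakharov equations in one space dimension}, RIMS K\^oky\^uroku \textbf{908} (1995).
\bibitem{Pe} G. Perelman, \emph{Two soliton collision for nonlinear Schr\"odinger equations in dimension 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011).
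\bibitem{Ri} G. Rialland, \emph{Multi-solitary waves for the one-dimensional Zakharov system}, arXiv:2412.14772.
\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985).
\bibitem{Wu} Y. Wu, \emph{Orbital stability of solitary waves of Zakharov system}, J. Math. Phys. \textbf{35} (1994).
\bibitem{YO} N. Yajima and M. Oikawa, \emph{Formation and interaction of sonic-Langmuir solitons: inverse scattering method}, Progr. Theoret. Phys. \textbf{56} (1976).
\bibitem{Za} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP \textbf{35} (1972).
\end{thebibliography}

\end{document}
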